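# THICK POINTS OF THE LOG-CORRELATED GAUSSIAN FIELD PERCOLATE IN ALL DIMENSIONS $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the connectivity of the set of thick points of the log-correlated Gaussian field on $\mathbb R^d$. Thick points are known to be totally disconnected when $d=2$, and to contain an unbounded path when $d$ is sufficiently large. We show that for every $d\ge3$ and small $\alpha>0$, the points of thickness at least $\alpha$ almost surely contain an unbounded continuous path. It follows that in all these dimensions the distance exponent of the exponential metric is negative for large values of its parameter. The proof constructs a random rough surface on which the field exceeds, by a linearly growing amount, a copy of the field that is independent of the surface. Paths are then built on this surface by sprinkling and a cascade of crossing events.

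## 0. Introduction

The log-correlated Gaussian field extends the planar Gaussian free field to higher dimensions, and its thick points carry the measures of Gaussian multiplicative chaos, see [10], [11]. This article asks whether one can travel through space along thick points.

Here is the setting. Let $K:\mathbb R^d\to[0,\infty)$ be smooth, radial and supported in $B(0,\frac12)$, with $\int K^2=1$. Let $W$ be a white noise on $\mathbb R^d\times(0,1]$ with intensity $t^{-d-1}dy\,dt$. For an interval $I\subseteq(0,1]$ bounded away from $0$, and $n\in\mathbb N$, we set
$$h_I(x)=\int_{\mathbb R^d\times I}K\Big(\frac{x-y}{t}\Big)\,W(dy,dt),\qquad h_n=h_{(e^{-n},1]}. \tag{0.1}$$
The smooth field $h_n$ has variance $n$. As $n\to\infty$ it converges, as a distribution, to the log-correlated field, up to the addition of a smooth function. The set of points of thickness at least $\alpha>0$ is
$$\mathcal T_\alpha=\{x\in\mathbb R^d;\ \liminf_n h_n(x)/n\ge\alpha\}. \tag{0.2}$$
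It has Lebesgue measure zero.

Aru, Papon and Powell [1] proved that the thick points of the planar free field are totally disconnected. Ding, Gwynne and Zhuang [7] discovered that thick points contain an unbounded path when $d$ is sufficiently large. This leaves the problem of finding the dimension at which the behavior changes. To our knowledge it was not known whether $\mathcal T_\alpha$ has a non-trivial connected component for any $\alpha>0$ when $d=3$ or $4$. Theorem 5.1 settles the problem:
$$\text{for each } d\ge3 \text{ there is } \alpha>0 \text{ such that a.s. } \mathcal T_\alpha \text{ contains an unbounded continuous path.} \tag{0.3}$$
The path can be found in any tube around a given line.

One motivation comes from the exponential metrics of [6],
$$D^\xi_n(U,V)=\inf_\pi\int_\pi e^{\xi h_n}\,ds,\qquad \xi>0, \tag{0.4}$$
where $\pi$ runs over piecewise smooth paths from $U$ to $V$. The distance exponent $Q(\xi)$, when it exists, is defined by $D_n^\xi=e^{-n(1-\xi Q)+o(n)}$. In the plane it is positive for all $\xi$, see [5]. In high dimension it becomes negative for large $\xi$, see [7]. Corollary 5.2 shows that this second regime is present as soon as $d\ge 3$:
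$$Q(\xi)\le d/\xi-\alpha . \tag{0.5}$$

We now comment on the proofs. In dimension three, excursion sets above a small positive level are known to percolate for the discrete free field [8] and for a class of smooth fields [9]. One would like to collect such a gain at every scale. However, the path found at one scale leaves a tube too narrow for the next scale, and skipping scales may cost more than has been gained. In a plane the situation is reversed: self-duality makes all scales free of cost, but nothing can be gained.

We combine the two effects on a random surface. At each scale the surface is pushed slightly to one side or the other, according to the normal slope of the field. Theorem 3.1 shows that a deformation of relative size $\delta$ produces a gain of at least $\delta^{3/2}$ per step, at *every* point of the surface. Such deformations would eventually destroy the planar geometry. We prevent this with the corrugations of Nash [15] and Kuiper [13], in the spirit of the snowflake embeddings of David and Toro [4]. The deviation from planarity then costs only $O(\delta^2\log\frac1\delta)$ per step, which is much less than the gain.

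It remains to pass from crossing estimates for one rectangle to a single path that is good at all scales. For this we use the main idea of Sznitman [18]. A small change of level, the *sprinkling*, pays for the removal of long-range dependence. Blocking events *cascade* to well separated boxes indexed by a dyadic tree, so that their probability decays doubly exponentially in the depth of the tree. Sprinkled decoupling for Gaussian fields has been developed in [14], [17], and the nesting of crossings goes back to fractal percolation [3].

The article is organized as follows. Section 1 collects Gaussian and planar tools. Section 2 constructs the surface, and Section 3 couples it with the field. Section 4 contains the crossing estimate, the cascade and the construction of the path. The main results are proved in Section 5.

Throughout, $d\ge3$. Positive constants $c,C$, and those implicit in $O(\cdot)$, may change from line to line, while numbered constants are fixed. They depend only on $d$, $K$ and some fixed cutoff functions. In particular they do not depend on the parameters $\delta$ and $r_0$ introduced below.

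## 1. Notation and preliminary facts

In this section we fix the scales and gather the tools that we need.

We identify $\mathbb R^2\subset\mathbb R^3\subseteq\mathbb R^d$ with coordinate subspaces. With $\kappa=K*K$, the field $h_I$ has covariance $\int_I\kappa((x-x')/t)\,dt/t$. The function $\kappa$ is smooth, radial, non-negative and supported in the unit ball, and $\kappa(0)=1$. Hence
$$\mathbb E[(h_I(x)-h_I(x'))^2]\le C|x-x'|^2/(\inf I)^2. \tag{1.1}$$

The parameter $\delta$ is a negative integer power of $10$, always assumed small enough, and $r_0\in(0,1]$ is arbitrary. For $k\ge0$ we set
$$r_k=\delta^{2k}r_0,\qquad \ell_k=\delta r_k,\qquad \lambda_k=e^{k\delta^2},\qquad \rho_k=\lambda_kr_k, \tag{1.2}$$
and $\ell_{-1}=\infty$. The lengths $r_k,\ell_k$ will be used in the plane that parametrizes the surface, and $\rho_k$ in $\mathbb R^d$. For $k\ge 1$ we further define
$$I_k=(\delta\rho_k,\delta\rho_{k-1}],\qquad \Lambda=\log\frac{\rho_{k-1}}{\rho_k}=2\log\frac1\delta-\delta^2,\qquad q=\delta^{1/(10d)},\qquad \varepsilon=\delta q^4 . \tag{1.3}$$

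We use three known results.

* A Gaussian vector with non-negative covariances is positively associated [16].
* Suppose that $T$ is $1$-Lipschitz for the sup-norm and that the coordinates of the Gaussian vector $X$ have variance at most $v$. Then
$$\mathbb P[|T(X)-\mathbb ET(X)|\ge t\sqrt v]\le 2e^{-t^2/2}. \tag{1.4}$$
* (Theorem 1 of [12].) Consider a positively associated bond percolation invariant under the symmetries of $\mathbb Z^2$. If $[-3n,3n]\times[-n,n]$ is crossed in the short direction with probability at least $\frac12$, then it is crossed in the long direction with probability at least a universal $c>0$.

**Lemma 1.1.** *Let $n\ge C$, and let $Y$ be a continuous centered Gaussian field indexed by a subset of $B(0,e^n)\subset\mathbb R^{d+2}$, with variances at most $v$. Assume that $\|Y(x)-Y(x')\|_2\le e^{3n}|x-x'|^{1/2}$ when $|x-x'|\le1$. Then*
$$\mathbb P[\sup|Y|>C\sqrt{nv}+1]\le e^{-n}.$$

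*Proof.* Take an $e^{-10n}$-net of the index set, with at most $e^{Cn}$ points. On the net, use a union bound. The oscillation of $Y$ within distance $e^{-10n}$ of a net point has mean at most $Ce^{-2n}$ by Dudley's bound. By (1.4) it exceeds $1$ with probability at most $2\exp(-ce^{4n})$. ∎

The next lemma rests on Gaussian interpolation, as in [2]. It is essential for us that the bound is linear in the difference of the covariances. For a centered Gaussian vector $X$ with invertible covariance $\Sigma$, we write $\|f\|_X=(f^T\Sigma^{-1}f)^{1/2}$ for the Cameron–Martin norm.

**Lemma 1.2.** *Let $X_0,X_1$ be centered Gaussian vectors in $\mathbb R^p$ with covariances $\Sigma_0,\Sigma_1$, where $\Sigma_0$ is invertible, and put $D=\Sigma_1-\Sigma_0$. If $T$ is $1$-Lipschitz for the sup-norm, then*
$$|\mathbb ET(X_1)-\mathbb ET(X_0)|\le\sqrt{2\log 2p}\ \max_x\|D(x,\cdot)\|_{X_0}.$$

*Proof.* By mollification we may assume that $T$ is smooth, with $\|\nabla T\|_1\le1$ and bounded second derivatives. Take $X_0,X_1$ independent, and set $X_t=\sqrt t\,X_1+\sqrt{1-t}\,X_0$ and $Y=D\Sigma_0^{-1}X_0$. Then $\operatorname{Cov}(Y(x),X_t(y))=\sqrt{1-t}\,D(x,y)$. Two Gaussian integrations by parts give
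$$\frac d{dt}\mathbb ET(X_t)=\frac12\sum_{x,y}D(x,y)\,\mathbb E\,\partial_x\partial_yT(X_t)=\frac{\mathbb E[Y\cdot\nabla T(X_t)]}{2\sqrt{1-t}}.$$
The numerator is at most $\mathbb E\|Y\|_\infty$ in absolute value, and $Y(x)$ has standard deviation $\|D(x,\cdot)\|_{X_0}$. Integrating over $t$ proves the claim. ∎

The last lemma turns a random gain, which may be close to zero, into an almost uniform one. Let $\Psi$ be the standard Gaussian distribution function.

**Lemma 1.3.** *Let $X$ be standard Gaussian and $Y$ the modulus of an independent standard Gaussian. Let $F$ be the distribution function of $Z=X+\varepsilon Y$. Then $N=\Psi^{-1}(F(Z))$ is standard Gaussian, and*
$$Z-\sqrt{1+\varepsilon^2}\,N\ge c\varepsilon-\varepsilon^2(|Z|+|N|).$$

*Proof.* The first claim holds because $F$ is continuous. Since $F\le\Psi$, we have $N\le Z$. When $|t|\le1/\varepsilon$, the Gaussian density varies by a factor at most $e^2$ on $[t-\varepsilon,t]$. Therefore
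$$F(t)\le\Psi(t)-\mathbb P[Y\ge1]\,(\Psi(t)-\Psi(t-\varepsilon))\le\Psi(t-c\varepsilon),$$
with $c=e^{-2}\mathbb P[Y\ge1]$. Thus $Z-N\ge c\varepsilon\,1\{|Z|\le1/\varepsilon\}\ge c\varepsilon-\varepsilon^2|Z|$, and the inequality follows. ∎

## 2. A corrugated surface

In this section we attach to any family of signs a sequence of smooth maps $u_k:\mathbb R^2\to\mathbb R^3$. The construction is deterministic, and all bounds are uniform in the signs. The main point, in Proposition 2.1, is that $u_k$ is locally a similarity up to an error $O(\delta^2)$ that does not accumulate with $k$.

A *cell* is a pair $Q=(k,v)$, with *level* $k\ge1$ and $v\in\mathbb Z^2$. Its *type* $i(v)\in\{1,2,3,4\}$ labels the class of $v$ modulo $2\mathbb Z^2$. We are given signs $\sigma_Q=\pm1$. We fix a smooth $\chi:\mathbb R^2\to[0,1]$, equal to $1$ on $B(0,0.9)$ and supported in $B(0,1)$.

Let $\theta_0,\theta_1,\theta_2$ be unit vectors of $\mathbb R^2$ at mutual angles $2\pi/3$, with indices read modulo $3$. A symmetric $2\times2$ matrix $g$ has a unique expansion $g=\sum_j[g]_j\,\theta_j\otimes\theta_j$, and $[\mathrm{Id}]_j=\frac23$. We will maintain the following two conditions on all of $\mathbb R^2$, with Euclidean norms on tensors:
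$$|D^2u_k|\le4\delta\lambda_k/r_k, \tag{2.1}$$
$$\Big|\big[\lambda_k^{-2}Du_k^TDu_k\big]_{k-j}-\tfrac23(1-2j\delta^2)\Big|\le(j+1)\frac{\delta^2}{10},\qquad j=0,1,2. \tag{2.2}$$
We take for $u_0$ a linear map into $\mathbb R^2$ that preserves the first axis and makes the left side of (2.2) vanish.

Assume that $u_{k-1}$ satisfies these conditions, and put $U(x)=u_{k-1}(r_kx)/\rho_k$. Then $|D^2U|\le4\delta^3$ and $DU^TDU=\mathrm{Id}+O(\delta^2)$. Let $P$ be the convolution of $DU$ with a fixed smooth probability density supported in $B(0,1)$. Let $\nu$ be the normalized cross product of the columns of $P$. Then $P-DU$, and the first two derivatives of $P$ and $\nu$, are $O(\delta^3)$. We define $a>0$ by
$$a^2=\tfrac23-[P^TP]_k .$$
This is legitimate: (2.2) at level $k-1$, with $j=2$, gives $|a^2-4\delta^2|\le0.3\,\delta^2+O(\delta^3)$. So $3\delta^2\le a^2\le5\delta^2$, and the first two derivatives of $a$ are $O(\delta^2)$.

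Writing $\theta=\theta_k$, we set for $0\le i\le4$
$$\zeta_k^i(x)=\sqrt2\,a(x)\sin(\theta\cdot x)+\delta\sum_{v:\,i(v)\le i}q^{i(v)}\sigma_{(k,v)}\,\chi(x-v), \tag{2.3}$$
and then
$$U^+=U+\zeta_k^4\,\nu-\tfrac14a^2\sin(2\theta\cdot x)\,P\theta,\qquad u_k(x)=\rho_kU^+(x/r_k). \tag{2.4}$$
The oscillating terms form a Nash–Kuiper corrugation, which corrects the metric. The bumps carrying the signs will produce the gain in Section 3.

**Proposition 2.1.** *Conditions (2.1) and (2.2) hold for all $k\ge0$. Moreover*
$$|u_{k+1}-u_k|\le C\delta\rho_{k+1}, \tag{2.5}$$
$$Du_k(x)^TDu_k(x')=\lambda_k^2\,(\mathrm{Id}+O(\delta^2))\quad\text{when } |x-x'|\le10\ell_{k-1}, \tag{2.6}$$
$$|u_k(x)-u_k(x')|\ge0.99\,\lambda_k\min(|x-x'|,10\ell_{k-1})\quad\text{for all }x,x'. \tag{2.7}$$

*Proof.* Differentiating (2.4) gives
$$DU^+=P+\nu\otimes\big(\sqrt2\,a\cos(\theta\cdot x)\,\theta+O(\delta q)\big)-\tfrac12a^2\cos(2\theta\cdot x)\,(P\theta)\otimes\theta+O(\delta^3). \tag{2.8}$$
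We have $P^T\nu=0$, $P^TP=\mathrm{Id}+O(\delta^2)$ and $2\cos^2t-\cos2t=1$. Hence
$$(DU^+)^TDU^+=P^TP+a^2\,\theta\otimes\theta+O(\delta^2q).$$
The left side is $\lambda_k^{-2}Du_k^TDu_k$, evaluated at $r_kx$. Its coefficient of index $k$ is $\frac23+O(\delta^2q)$, by the choice of $a$. Its two other coefficients are those of level $k-1$ multiplied by $e^{-2\delta^2}$, up to $O(\delta^2q)$. This proves (2.2). One more differentiation gives $|D^2U^+|\le\sqrt2\,a+O(\delta q)\le4\delta$, which is (2.1). The bound (2.5) is immediate from (2.4).

The claims (2.6) and (2.7) are clear for $k=0$, so let $k\ge1$. After rescaling, the two points in (2.6) are at distance at most $10/\delta$. Over this distance $P$ and $\nu$ vary by $O(\delta^2)$. Let $P_0,\nu_0$ be their values at the first point. By (2.8), at both points
$$DU^+=P_0+\nu_0\otimes O(\delta)+O(\delta^2).$$
Since $P_0^T\nu_0=0$, we obtain (2.6).

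Integrating (2.6) along a segment shows that
$$|u_k(x)-u_k(x')|=\lambda_k|x-x'|\,(1+O(\delta^2))\quad\text{when }|x-x'|\le10\ell_{k-1}. \tag{2.9}$$
This gives (2.7) for such pairs. When $|x-x'|>10\ell_{k-1}$, we have
$$|u_{k-1}(x)-u_{k-1}(x')|\ge10(1-C\delta^2)\lambda_{k-1}\ell_{k-1}.$$
Indeed, this follows from (2.9) at level $k-1$ if $|x-x'|\le10\ell_{k-2}$, and from (2.7) at level $k-1$ otherwise. By (2.5), $|u_k-u_{k-1}|\le C\delta^2\lambda_k\ell_{k-1}$, and (2.7) follows by induction. ∎

By (2.5) the maps $u_k$ converge uniformly to a map $\Phi$, which parametrizes our surface. It satisfies
$$|\Phi-u_k|\le C\delta^3\rho_k,\qquad |\Phi(x)-\Phi(x')|\le C|x-x'|^{1/2}\ \text{ when }|x-x'|\le1. \tag{2.10}$$
For the second bound, compare $\Phi$ with $u_k$, where $k\ge0$ is minimal with $r_{k+1}<|x-x'|$, and use $\lambda_k\le |x-x'|^{-1/2}$.

## 3. Coupling the surface and the field

We now choose the signs at random, in a way that depends on the field. Given a second white noise $\widetilde W$, we define $\widetilde h_I$ as in (0.1). We write
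$$h^{(m)}=\sum_{k=1}^mh_{I_k},\qquad \widetilde h^{(m)}=\sum_{k=1}^m\widetilde h_{I_k}.$$

**Theorem 3.1.** *One can couple white noises $W,\widetilde W$ and signs $\sigma$ so that $\widetilde W$ is independent of $\sigma$, and a.s., for all large $m$,*
$$h^{(m)}(\Phi(x))\ge\widetilde h^{(m)}(\Phi(x))+\delta^{3/2}m\qquad\text{for all } x\in\mathbb R^2 \text{ with } |x|\le m. \tag{3.1}$$

We first outline the proof. To each cell we attach two coefficients of the white noise. One raises the field near the cell, and the other tilts it in the normal direction. The sign $\sigma_Q$ is the sign of the tilt, so that the bump moves the surface uphill. Bumps of later types are lower by a factor $q$, so they cannot undo this gain. Their tilts are steeper by the inverse factor, so that all four types gain the same amount.

*Proof.* Let the $\sigma_Q$ be independent and uniform on $\{-1,1\}$.

*An orthonormal system.* Consider $Q=(k,v)$ of type $i$, and let $U$ be as in Section 2. Let $e_1,e_2$ be the columns of the isometric factor in the polar decomposition of $DU(v)$. Put $e_3=e_1\times e_2$, and complete with the standard vectors $e_4,\dots,e_d$. We give the point $u_{k-1}(r_kv)+\rho_k\sum_jy_je_j$ the local coordinates $(y_1,\dots,y_d)$, and write $y'=(y_1,y_2)$.

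Fix smooth $[0,1]$-valued functions $\varphi$ on $\mathbb R^2$ and $\psi$ on $\mathbb R^{d-2}$. We ask that $\varphi=1$ on $[-\frac12,\frac12]^2$, with support in $B(0,0.8)$, and that $\psi=1$ near $0$, with support in $B(0,0.01)$. In local coordinates we define two functions on $\mathbb R^d$:
$$p_Q=\varphi(y')\,\psi(y_3,\dots,y_d),\qquad p'_Q=q^{4-i}\,\big(y_3-\zeta_k^{i-1}(v+y')\big)\,p_Q . \tag{3.2}$$
With $s=q^5$, the eight intervals $I_{k,j}=(2^{-j}s\rho_k,\,2^{1-j}s\rho_k]$, $1\le j\le8$, are disjoint and contained in $I_k$. For a small constant $c_0$, the functions
$$c_0s^{d/2}\,p_Q\otimes1_{I_{k,i}},\qquad c_0s^{d/2}\,p'_Q\otimes1_{I_{k,i+4}} \tag{3.3}$$
have norm at most $1$ in $L^2(t^{-d-1}dy\,dt)$.

As $Q$ varies, all these functions have disjoint supports. Only cells of equal level and type need to be checked. By (2.7) their centers in $\mathbb R^d$ are at distance at least $1.9\rho_k$, whereas the supports in (3.2) have radius at most $0.81\rho_k$.

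We enlarge the Hilbert space to $\mathcal H=L^2(t^{-d-1}dy\,dt)\oplus\ell^2$. The fields (0.1) do not involve the second summand. By adding multiples of distinct basis vectors of $\ell^2$ to the functions (3.3), we obtain an orthonormal system $(\mathbf a_Q,\mathbf b_Q)_Q$ in $\mathcal H$. We group the cells according to $(k,i)$ and order the groups lexicographically. By construction,
$$\mathbf a_Q\text{ and }\mathbf b_Q\text{ depend only on the signs of groups preceding that of }Q. \tag{3.4}$$

*The two noises.* Take a white noise $W^0$ on $\mathcal H$, standard Gaussians $X_Q,V_Q$, and moduli $Y_Q$ of standard Gaussians, all independent and independent of $\sigma$. Define $Z_Q,N_Q$ from $X_Q,Y_Q$ as in Lemma 1.3, and set
$$\widetilde X_Q=\frac{N_Q-\varepsilon V_Q}{\sqrt{1+\varepsilon^2}},\qquad \widetilde Y_Q=\frac{\varepsilon N_Q+V_Q}{\sqrt{1+\varepsilon^2}} .$$
These are independent standard Gaussians, independent of $(\sigma,W^0)$, and $\widetilde X_Q+\varepsilon\widetilde Y_Q=\sqrt{1+\varepsilon^2}\,N_Q$. For $f\in\mathcal H$, let $f^\perp$ be its projection on the orthogonal complement of the system. We define
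$$W(f)=W^0(f^\perp)+\sum_Q\big(X_Q\langle f,\mathbf a_Q\rangle+\sigma_QY_Q\langle f,\mathbf b_Q\rangle\big),$$
and we define $\widetilde W$ by the same formula with $\widetilde X_Q,\widetilde Y_Q$ in place of $X_Q,Y_Q$. Conditionally on $\sigma$, $\widetilde W$ is a white noise. It is therefore independent of $\sigma$.

We check that $W$ is a white noise as well. Put $b_Q=\langle f,\mathbf b_Q\rangle$. Given $\sigma$ and $Y$, the variable $W(f)$ is Gaussian with mean $\sum\sigma_QY_Qb_Q$ and variance $\|f\|^2-\sum b_Q^2$. The $\sigma_QY_Q$ are independent standard Gaussians. By (3.4), the series giving the mean converges as an $L^2$-martingale along the groups. For the same reason, the products of the terms $\exp(\mathrm i\sigma_QY_Qb_Q+b_Q^2/2)$ over the first $n$ groups form a bounded martingale of mean one. Hence $\mathbb E\,e^{\mathrm iW(f)}=e^{-\|f\|^2/2}$. Since $W$ is linear in $f$, it is a white noise.

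*Values on the surface.* Let $A_Q(x)$ and $B_Q(x)$ be the scalar products of $\mathbf a_Q$ and $\mathbf b_Q$ with the function $K((\Phi(x)-y)/t)\,1_{I_k}(t)$. They are equal to
$$\mu=c_0\,s^{d/2}\,(\log 2)\int K$$
times the averages of $p_Q$ and $p'_Q$ against one and the same radial probability density, centered at $\Phi(x)$ and of radius at most $s\rho_k$. In particular $0\le A_Q\le\mu$.

Write $x=r_k(v+x')$. If $A_Q(x)$ or $B_Q(x)$ is non-zero, then $|u_{k-1}(x)-u_{k-1}(r_kv)|\le0.83\rho_k$, and (2.7) forces $|x'|\le0.9$. When $|x'|\le0.9$, (2.4) and (2.10) show that $\Phi(x)$ has local coordinates
$$(x',\,\zeta_k^4(v+x'),\,0,\dots,0)+O(\delta^2).$$
In particular $\psi=1$ throughout the averaging region. It follows that
$$A_Q(x)\ge\mu/2\quad\text{when }x'\in[-\tfrac12,\tfrac12]^2. \tag{3.5}$$

In the average defining $B_Q(x)$, reflection symmetry allows us to replace $y_3$ by the third coordinate of $\Phi(x)$. Furthermore $\zeta_k^{i-1}$ is $C\delta$-Lipschitz, and by (2.3)
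$$\zeta_k^4(v+x')-\zeta_k^{i-1}(v+x')=\sigma_Q\,\delta q^i+O(\delta q^{i+1}).$$
We conclude that for all $x$,
$$B_Q(x)=q^{4-i}\big(\sigma_Q\,\delta q^i+O(\delta q^{i+1}+\delta s+\delta^2)\big)A_Q(x)=\varepsilon\,(\sigma_Q+O(q))\,A_Q(x). \tag{3.6}$$

*The gain.* The difference $(h_{I_k}-\widetilde h_{I_k})(\Phi(x))$ is the sum, over the cells of level $k$, of
$$(X_Q-\widetilde X_Q)\,A_Q(x)+\sigma_Q(Y_Q-\widetilde Y_Q)\,B_Q(x).$$
By (3.6) this term equals
$$\Big(Z_Q-\sqrt{1+\varepsilon^2}\,N_Q+O\big(\varepsilon q\,|Y_Q-\widetilde Y_Q|\big)\Big)A_Q(x).$$
Put $M_Q=|Z_Q|+|N_Q|+Y_Q+|\widetilde Y_Q|$. Lemma 1.3 and (3.5) yield
$$(h_{I_k}-\widetilde h_{I_k})(\Phi(x))\ge\mu\varepsilon\Big(c-Cq\sum_{v:\,|x-r_kv|\le r_k}M_{(k,v)}\Big). \tag{3.7}$$

Let $\hat x\in r_m\mathbb Z^2$ be closest to $x$. For $k\le m$, the sum in (3.7) only involves the at most $25$ cells with $|\hat x-r_kv|\le2r_k$. The $M_Q$ are independent, and $\mathbb E\,e^{M_Q}\le C$. When $m$ is large and $|x|\le m$, there are at most $e^{3\Lambda m}$ possible points $\hat x$. By the exponential Chebyshev inequality and the Borel–Cantelli lemma, a.s. for large $m$, the sums in (3.7) add up over $k\le m$ to at most $C\Lambda m$, uniformly in $|x|\le m$.

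Since $q\Lambda\to0$ as $\delta\to0$, the total gain is at least $c\mu\varepsilon m$. Finally $\mu\varepsilon=c\,\delta q^{4+5d/2}\ge c\,\delta q^{4d}=c\,\delta^{7/5}$, and (3.1) follows. ∎

## 4. Cascading events and the sprinkling technique

In this section the signs are fixed, and probabilities refer to $\widetilde W$. We construct a path on the surface along which $\widetilde h^{(m)}$ loses only $O(\delta^2\Lambda)$ per level. Proposition 4.1 is the initial crossing estimate, Theorem 4.2 amplifies it by a cascade, and Theorem 4.3 assembles the path.

For $0\le l<m$ and $x\in\mathbb R^2$ we define
$$G_{l,m}(x)=\sum_{l<k\le m}\widetilde h_{I_k}(u_k(x)).$$
The summands are independent, and $G_{l,m}$ has variance $w=(m-l)\Lambda$. From (1.1) and (2.6) we get
$$\|G_{l,m}(x)-G_{l,m}(x')\|_2\le C|x-x'|/\ell_m . \tag{4.1}$$
If $|x-x'|\ge2\ell_{k-1}$, then $|u_k(x)-u_k(x')|>\sup I_k$ by (2.7). Hence
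$$\text{the restrictions of }G_{l,m}\text{ to sets at distance at least }2\ell_l\text{ are independent.} \tag{4.2}$$

We assign to each edge of $\ell_m\mathbb Z^2$ the value of the field at its midpoint. A *brick* is an axis-parallel rectangle with sides $3\ell_l$ and $\ell_l$ and corners in $\ell_l\mathbb Z^2$. For a brick $R$, let $T_R$ be the maximum, over lattice paths crossing $R$ in the long direction, of the smallest value on the path. It is a $1$-Lipschitz function of the edge values for the sup-norm.

**Proposition 4.1.** *For every brick $R$, one has $\mathbb E\,T_R(G_{l,m})\ge-C(\delta^2w+\sqrt w)$.*

*Proof.* Define the flat field $\overline G$ like $G_{l,m}$, with $u_k(x)$ replaced by $\lambda_kx$. Its covariance is
$$\int_J\kappa\Big(\frac{x-y}\tau\Big)\frac{d\tau}\tau,\qquad J=\bigcup_{l<k\le m}(\ell_k,\,e^{-\delta^2}\ell_{k-1}].$$
This field is stationary and isotropic, with non-negative covariances. The edges where $\overline G\ge0$ thus form an invariant, positively associated bond percolation. It is self-dual, because an edge and its dual edge have the same midpoint. So $R$ is crossed in the short direction with probability at least $\frac12$, and [12] gives $\mathbb P[T_R(\overline G)\ge0]\ge c$. By (1.4),
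$$\mathbb E\,T_R(\overline G)\ge-C\sqrt w. \tag{4.3}$$

We now compare the two fields. Rescale the plane so that $\ell_l=1$, and write $\eta$ for the mesh. Then $\log(1/\eta)\le2w$, and the number $p$ of edges in $R$ satisfies $\log 2p\le Cw$. Let $D(x,y)$ be the covariance of $G_{l,m}$ minus that of $\overline G$. We claim that
$$D(x,y)=0\ \text{ for }|x-y|\ge2,\qquad|\nabla_yD(x,y)|\le\frac{C\delta^2}{|x-y|+\eta}. \tag{4.4}$$

Write $\kappa(z)=\kappa_0(|z|^2)$ with $\kappa_0$ smooth, and put $S(y)=\lambda_k^{-2}|u_k(x)-u_k(y)|^2$. Level $k$ contributes to $D$ the integral against $d\tau/\tau$, over the $k$-th interval of $J$, of
$$\kappa_0(S(y)/\tau^2)-\kappa_0(|x-y|^2/\tau^2).$$
By (2.7) this vanishes when $|x-y|\ge2\tau$. When $|x-y|\le2\tau$, (2.6) gives
$$S(y)=|x-y|^2(1+O(\delta^2)),\qquad\nabla S(y)=2(y-x)+O(\delta^2|x-y|).$$
So the gradient of the integrand is $O(\delta^2/\tau)$. Integrating over $\tau\ge\max(\eta,|x-y|/2)$ proves (4.4).

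Let $X_0$ and $X_1$ be the vectors of edge values of $\overline G$ and $G_{l,m}$ in $R$, with an independent standard Gaussian added on each edge. This addition changes the expectations of $T_R$ by at most $C\sqrt w$. In view of (4.3) and Lemma 1.2, it suffices to show that $f=D(x,\cdot)$ satisfies
$$\|f\|_{X_0}\le C\delta^2\sqrt w. \tag{4.5}$$

Let $\varrho$ be a real Schwartz function on $\mathbb R^2$ with integral one and Fourier transform supported in $B(0,\frac12)$. Put $f_1=f*\eta^{-2}\varrho(\cdot/\eta)$ and $f_2=f-f_1$. Then $\|f\|_{X_0}$ is at most the Cameron–Martin norm of $f_1$ for $\overline G$, plus the $\ell^2$-norm of $f_2$ on the midpoints in $R$.

The restriction of $\kappa$ to $\mathbb R^2$ is positive definite, non-negative and supported in the unit disc. Its Fourier transform is therefore non-negative, and at least $c$ on the unit disc. The set $J$ fills at least half of the $d\tau/\tau$-measure of any interval $[\tau/2,\tau]\subseteq[\eta,1]$. Hence the spectral density of $\overline G$ is at least $c/(1+|\omega|^2)$ for $|\omega|\le1/(2\eta)$. By (4.4), the squared Cameron–Martin norm of $f_1$ is thus at most
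$$C\int(f^2+|\nabla f|^2)\le C\delta^4w .$$

To bound $f_2$, put $b=(|x-y|+\eta)/(2\eta)$. By (4.4), $|f(y)-f(y-\eta z)|$ is at most $C\delta^2|z|/b$ when $|z|\le b$, and at most $C\delta^2|z|$ for all $z$. Integrating against $|\varrho(z)|$ gives $|f_2(y)|\le C\delta^2/b$. The sum of $f_2^2$ over the midpoints in $R$ is therefore at most $C\delta^4\log(1/\eta)$. This proves (4.5). ∎

We call an edge of $\ell_m\mathbb Z^2$ *$(l,m)$-open* if its value for $G_{l,m}$ is at least $-c_1(\delta^2w+\sqrt w)$, and closed otherwise. The constant $c_1$ is chosen below. Let $E(x,L)$ be the event that $B(x,10L)$ contains a dual path of diameter at least $L$ that crosses only closed edges. These events cascade, in the manner of Section 3 of [18].

**Theorem 4.2.** *One can choose $c_1$ so that for all $l<m$, $j\ge1$ and $x\in\mathbb R^2$,*
$$\mathbb P[E(x,100^j\ell_l)]\le e^{-2^j}. \tag{4.6}$$

*Proof.* Let $L=100^j\ell_l$, and let $p_j$ be the supremum over $x$ of the left side of (4.6). A path realizing $E(x,100L)$ has two points at distance at least $100L$. Each of them starts a subpath of diameter at least $L$ that stays within distance $2L$ of it. Therefore
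$$E(x,100L)\subseteq\bigcup_{x',x''}E(x',L)\cap E(x'',L),$$
where $x',x''$ run over the points of $L\mathbb Z^2\cap B(x,1001L)$ with $|x'-x''|\ge98L$. The two events in each term are independent by (4.2). Hence $p_{j+1}\le c_2\,p_j^2$ with an absolute constant $c_2\ge1$, and it suffices to arrange that $c_2p_1\le e^{-2}$.

Suppose that all bricks in $B(x,1100\ell_l)$ have an open crossing in the long direction. Then each square of the grid $\ell_l\mathbb Z^2$ that meets $B(x,1000\ell_l)$ is surrounded by an open circuit within the concentric square of side $3\ell_l$. In this case $E(x,100\ell_l)$ fails. The number of these bricks is bounded. By Proposition 4.1 and (1.4), $p_1$ is thus as small as we wish when $c_1$ is large. ∎

From now on $m_j=j^4$.

**Theorem 4.3.** *Almost surely, for each $\eta>0$ there is a continuous $\gamma:\mathbb R\to\mathbb R^2$ such that $|\gamma(t)-(t,0)|\le\eta$ for all $t$, and for every $R>0$,*
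$$\liminf_{j\to\infty}\ \frac1{m_j}\min_{|t|\le R}\widetilde h^{(m_j)}(\Phi(\gamma(t)))\ge-c_3\,\delta^2\Lambda. \tag{4.7}$$

*Proof.* At stage $j$ we write $m=m_j$, $m'=m_{j+1}$, $l=m+j$ and $L_j=100^j\ell_l$. Note that $L_j\le\ell_m$.

The range of dependence of $G_{m,m'}$ is as large as the tube in which the next path has to be found. We therefore discard its first $j$ levels, and pay for them by lowering the target by a negligible amount. This sprinkling makes room for a cascade of depth $j$.

Almost surely, for all large $j$, the following hold in $B(0,2j)$:

(a) No dual path of diameter at least $L_j$ crosses only $(l,m')$-closed edges.

(b) $|G_{m,l}|\le j^{8/3}$.

(c) The field $G_{0,m}$ varies by at most $j^{8/3}$ over distances up to $100\ell_m$. The same holds for $G_{l,m'}$ over distances up to $\ell_{m'}$.

(d) $|\widetilde h^{(m)}\circ\Phi-G_{0,m}|\le C\delta^2\Lambda m$.

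Indeed, (a) follows from (4.6), a union bound over at most $e^{C\Lambda j^4}$ centers, and the Borel–Cantelli lemma. The other claims follow from Lemma 1.1 with $n=\Lambda m'$. The regularity it requires comes from (1.1), (2.10) and (4.1). The variances are $j\Lambda$ in (b), and at most $C$ in (c), where the index is a pair of points. In (d), (1.1) and (2.10) bound the variance by
$$\sum_{k\le m}C\,\frac{(\delta^3\rho_k)^2}{(\delta\rho_k)^2}\le C\delta^4m .$$

By (a) and planar duality, every $3L_j\times L_j$ rectangle with corners in $L_j\mathbb Z^2$, horizontal or vertical, that lies in $B(0,2j-1)$ has an open crossing in the long direction. For a square of this grid, the crossings of the two rectangles concentric with it form a connected set. The sets attached to adjacent squares intersect. Following them shows that any path in $B(0,j+2)$ is within uniform distance $10L_j$ of a suitably parametrized path of $(l,m')$-open edges.

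Start from $\gamma_{j_0}(t)=(t,0)$, with $j_0$ large. Given $\gamma_j$, let $\gamma_{j+1}$ on $[-j,j]$ be such an open approximation of $\gamma_j$. Let $\gamma_{j+1}=\gamma_j$ outside $[-j-1,j+1]$, and interpolate the difference linearly in between. Then $|\gamma_{j+1}-\gamma_j|\le10\ell_{m_j}$. The paths converge uniformly to a continuous path $\gamma$, with $|\gamma-\gamma_j|\le20\ell_{m_j}$. For $j_0$ large, $\gamma$ is within $\eta$ of $\gamma_{j_0}$.

We have $G_{0,m'}=G_{0,m}+G_{m,l}+G_{l,m'}$. By (b), (c) and the definition of open edges, for large $j$ and $|t|\le j$,
$$G_{0,m_{j+1}}(\gamma_{j+1}(t))\ge G_{0,m_j}(\gamma_j(t))-c_1\delta^2\Lambda\,(m_{j+1}-m_j)-4j^{8/3}.$$
We sum these inequalities from a fixed large index exceeding $R$. The error terms add up to $o(m_j)$. We then replace $\gamma_j$ by $\gamma$ using (c), and $G_{0,m_j}$ by $\widetilde h^{(m_j)}\circ\Phi$ using (d). This gives (4.7). ∎

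## 5. Percolation of thick points and exponential metrics

We now combine the gain of Section 3 with the path of Section 4.

**Theorem 5.1.** $(d\ge3)$ *There is $\alpha>0$ with the following property. For each affinely parametrized line $\Delta:\mathbb R\to\mathbb R^d$ and each $\eta>0$, there is a.s. a continuous $\Gamma:\mathbb R\to\mathbb R^d$ such that $|\Gamma-\Delta|\le\eta$ and*
$$\liminf_{n\to\infty}\ \frac1n\min_{|t|\le R}h_n(\Gamma(t))\ge\alpha\qquad\text{for all }R>0. \tag{5.1}$$
*In particular, $\mathcal T_\alpha$ a.s. contains an unbounded continuous path.*

*Proof.* Fix $\delta$ so small that the previous sections apply and $c_3\delta^2\Lambda\le\frac12\delta^{3/2}$. Set
$$\alpha=\frac{\delta^{3/2}}{2\Lambda}.$$
The law of the field is invariant under isometries. After reparametrizing, we may therefore assume that $\Delta(t)=u_0(t,0)$. By (2.10) we can choose $r_0$ so that $|\Phi-u_0|\le\eta/2$.

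We use the coupling of Theorem 3.1. Since $\widetilde W$ is independent of the signs, Theorem 4.3 applies conditionally on them. Take the path $\gamma$ that it provides, with $\eta/4$ in place of $\eta$, and put $\Gamma=\Phi\circ\gamma$. Then $|\Gamma-\Delta|\le\eta$. By (3.1) and (4.7), uniformly in $|t|\le R$,
$$h^{(m_j)}(\Gamma(t))\ge\big(\tfrac12\delta^{3/2}-o(1)\big)\,m_j .$$

Let $n_j=\log(1/(\delta\rho_{m_j}))$, so that $n_j-\Lambda m_j$ is constant. For an integer $n\in[n_j,n_{j+1})$ we have
$$h_n=h_{(\delta\rho_0,1]}+h^{(m_j)}+h_{(e^{-n},e^{-n_j}]} .$$
The first term is a fixed continuous function. The last term has variance at most $C\Lambda j^3=o(n)$. By Lemma 1.1 and the Borel–Cantelli lemma, it is a.s. $o(n)$ uniformly on compact sets. Since $n/m_j\to\Lambda$, we obtain (5.1). ∎

**Corollary 5.2.** $(d\ge3)$ *Let $U,V\subseteq\mathbb R^d$ be non-empty open sets. Almost surely, for all $\xi>0$,*
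$$\limsup_{n\to\infty}\frac1n\log D_n^\xi(U,V)\le d-1-\alpha\xi. \tag{5.2}$$
*In particular (0.5) holds, and the exponent $Q(\xi)$, whenever it exists, is negative for $\xi>d/\alpha$.*

*Proof.* Apply Theorem 5.1 to $-W$ and to a line that meets $U$ and $V$. We obtain a compact path from $U$ to $V$ on which $h_n\le-\alpha n+o(n)$ uniformly. It meets $O(e^{dn})$ closed cubes of the grid $e^{-n}\mathbb Z^d$, with a constant depending on the path. Their union contains a polygonal path from $U$ to $V$ of length $O(e^{(d-1)n})$. By (1.1) and Lemma 1.1, a.s. for large $n$, the oscillation of $h_n$ on each of these cubes is at most $C\sqrt n$. This proves (5.2). ∎

**Remark 5.3.**

1) The white noise approximation is only a convenience. Suppose that other approximations $h'_n$ are such that the Gaussian fields $h'_n-h_n$ have variance $o(n)$ and the regularity required in Lemma 1.1. Then a.s. $h'_n-h_n=o(n)$ locally uniformly, so the set $\mathcal T_\alpha$, (5.1) and (5.2) are unchanged. This covers convolutions of the limiting field with a smooth compactly supported mollifier at scale $e^{-n}$.

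2) The value of $\alpha$ obtained here is very small, and we have not tried to optimize it. What is the supremum of the $\alpha$ for which $\mathcal T_\alpha$ contains an unbounded path, and is $\mathcal T_\alpha$ totally disconnected above this value? One may also ask whether there is a path along which $h_n/n$ converges exactly to a prescribed small $\alpha$. Our construction only bounds the lower limit.
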